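\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{Bi-Lipschitz embeddings of $\RCD(K,N)$ spaces into $L^2$\\ and the non-collapsed condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether the heat kernel embedding of an $\RCD$ space into $L^2$ can be corrected so as to preserve distances up to a constant. We prove that this is possible on every ball of a non-collapsed $\RCD(K,n)$ space, with distortion of order $\sqrt{1+\log(1/v)}$, where $v$ is the volume ratio of the ball. The non-collapsed condition cannot be dropped. We construct a complete manifold of positive Ricci curvature, and a compact Ricci limit space, which have no bi-Lipschitz embedding into $L^1$, hence none into a Hilbert space or a Euclidean space.
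\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M^n,g)$ be a closed Riemannian manifold with heat kernel $p$. B\'erard-Besson-Gallot \cite{BBG} showed that $\Phi_t(x):=p(x,\cdot,t)$ embeds $M^n$ into $L^2$, and that
\begin{equation}\label{eq:bbg}
c(n)t^{(n+2)/2}\Phi_t^*g_{L^2}=g-\frac{2t}{3}\Big(\Ric^g-\frac12\mathrm{Scal}^g g\Big)+O(t^2)\qquad(t\to0^+).
\end{equation}
Thus curvature measures the failure of $\Phi_t$ to be isometric. The purpose of this paper is to decide when the \emph{distance} of a space with a lower Ricci bound can be recovered, up to a constant, from an embedding into $L^2$.

Let us recall what is known for $\RCD(K,N)$ spaces, the metric measure spaces with Ricci curvature at least $K$ and dimension at most $N$ in the synthetic sense. Ambrosio-Honda-Portegies-Tewodrose \cite{AHPT} proved that $\Phi_t$ is a topological embedding of any compact $\RCD(K,N)$ space, and they recovered the first term of \eqref{eq:bbg} in $L^p$. Honda-Zhu \cite{HZ} showed that a weak divergence free property of the second term singles out the \emph{non-collapsed} spaces of De Philippis-Gigli \cite{DG}, that is, the $\RCD(K,n)$ spaces whose reference measure is the Hausdorff measure $\cH^n$.

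These results concern tensors defined almost everywhere and give no lower bound on distances. Indeed, on a flat cone of angle $2\pi\alpha<2\pi$ with tip $o$, we have $\|\Phi_t(x)-\Phi_t(o)\|_{L^2}=O(\dist(x,o)^{\min\{2,1/\alpha\}})$ for each fixed $t$. See \cite{DZ,HS} for this degeneration on $\RCD$ spaces.

A map $F$ into a normed space is said to have \emph{distortion} at most $D$ if, after multiplying $F$ by a constant,
\[
\dist(x,y)\le\|F(x)-F(y)\|\le D\,\dist(x,y)\qquad\text{for all }x,y.
\]
Under a lower bound on \emph{sectional} curvature, balls embed into a Euclidean space with distortion depending only on the dimension, the curvature bound and the radius. This is a theorem of Zolotov \cite{Z}, following Eriksson-Bique \cite{EB} for two-sided bounds. Under a lower Ricci bound, Assouad's theorem \cite{A} embeds the snowflakes $\dist^{1-\epsilon}$. Cheeger's obstruction \cite{Ch} to embedding $\dist$ itself does not apply, because $\RCD(K,N)$ spaces are rectifiable \cite{MN}. The closest positive result we know is the recent preprint \cite{O}, which gives a bi-Lipschitz chart near each regular point of a non-collapsed space. It does not treat neighborhoods of arbitrary singular points.

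Our first result covers all points, with uniform constants. We write $K^-=\max\{0,-K\}$, and $\omega_n$ is the volume of the unit ball of $\R^n$.

\begin{theorem}[Non-collapsed spaces embed]\label{thm:main}
Let $(X,\dist,\cH^n)$ be a non-collapsed $\RCD(K,n)$ space with $n\ge2$. Assume that $\cH^n(B_R(o))\ge v\,\omega_nR^n$ for some $o\in X$, $R>0$ and $v\in(0,1]$. Then $(B_R(o),\dist)$ embeds into $\ell^2$ with distortion at most
\[
C(n,K^-R^2)\sqrt{1+\log(1/v)}.
\]
In particular, every compact non-collapsed $\RCD(K,n)$ space is bi-Lipschitz to a subset of $\ell^2$.
\end{theorem}

To our knowledge the uniform bound is new for smooth manifolds as well, and so is the following consequence.

\begin{corollary}\label{cor:avr}
Let $(X,\dist,\cH^n)$ be an $\RCD(0,n)$ space with $n\ge 2$ and
\[
v:=\lim_{R\to\infty}\frac{\cH^n(B_R(o))}{\omega_nR^n}>0.
\]
Then all of $X$ embeds into $\ell^2$ with distortion at most $C(n)\sqrt{1+\log(1/v)}$.
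\end{corollary}

In contrast with the sectional case, a volume assumption is needed, whichever embedding one uses. Recall that $\ell^2$ is isometric to a subspace of $L^1=L^1(0,1)$.

\begin{theorem}[Collapsed spaces need not embed]\label{thm:counter}\leavevmode
\begin{enumerate}
\item There is a complete Riemannian metric of positive Ricci curvature on $\R^{25}$ which has no bi-Lipschitz embedding into $L^1$. More precisely, for a fixed point $o$ and all large $R$, every embedding of $B_R(o)$ into $L^1$ has distortion at least
\[
c\,(\log R)^{1/4}(\log\log R)^{-1/2}.
\]
\item There is a compact $\RCD(K,25)$ space, for some $K<0$, which has no bi-Lipschitz embedding into $L^1$. It is a measured Gromov-Hausdorff limit of closed $25$-dimensional manifolds with $\Ric\ge K$.
\end{enumerate}
\end{theorem}

The balls in (1) have volume ratio at least $cR^{-25}$. Hence the optimal power of $\log(1/v)$ in Theorem \ref{thm:main} lies between $1/4$ and $1/2$, at least for $n=25$. We do not determine this power. We also leave open whether $\ell^2$ can be replaced by a finite dimensional space in Theorem \ref{thm:main}.

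Let us explain the proofs. For two points $x,y$ we consider
\[
\cA(t)=2t\int_X\frac{(p(y,z,t)-p(x,z,t))^2}{p(x,z,t)}\di\cH^n(z).
\]
When $K=0$ this is nonincreasing in $t$, and $-t\cA'(t)$ is the part of $\dist(x,y)^2$ that the heat kernel loses at time $t$. The infinitesimal version of $\cA$ is the Fisher metric of the heat kernel, recently used by Ge \cite{Ge}; see \cite{GM} for a related monotone family. The main point is to realize the loss as a squared distance in a Hilbert space. We do so by applying a square root of the Bochner formula to $\log p$. The quadratic form involved is a first order version of the integrand in Ni's entropy formula \cite{Ni}. The error is linear in the drop of the Bishop-Gromov ratio, so it is summable over all scales when the space is non-collapsed. Linear estimates in terms of such a drop are central in Cheeger-Jiang-Naber \cite{CJN}, and sums of volume ratios over scales control distortion in the measured descent of \cite{KLMN}.

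The examples of Theorem \ref{thm:counter} are warped metrics over a Heisenberg group, of the type introduced by Wei \cite{W}; see also Pan-Wei \cite{PW}. We choose the warping so that a twist of size $\vartheta$ at one scale stretches the horizontal metric by $1+O(\vartheta^2)$, while it adds a term of order $\vartheta$ to the squared distortion. The latter estimate comes from the inequality of Naor-Young \cite{NY}.

\section{Heat kernel and volume pinching}\label{sec:2}

In Sections \ref{sec:2}--\ref{sec:4}, $(X,\dist,\meas)$ is an $\RCD(-\kappa,n)$ space with $\meas=\cH^n$, $n\ge2$ and $0\le\kappa\le1$. We assume familiarity with first order calculus on such spaces \cite{Gi,EKS}. Positive constants $C,c$ depend only on $n$ and on any parameters displayed. Integrals without a specified measure or variable are over $X$ with respect to $\meas$. We put $\dist_x=\dist(x,\cdot)$ and $h_x=\dist_x^2/2$.

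\subsection{Volume pinching}

Let $V(r)$ be the volume of an $r$-ball in the $n$-dimensional model space with $\Ric=-\kappa$. The ratio $\theta(x,r):=\meas(B_r(x))/V(r)$ is nonincreasing in $r$ by the Bishop-Gromov inequality, and $\theta\le1$ by \cite{DG}. Define
\[
\delta(x,s):=\min\Big\{1,\log\frac{\theta(x,s)}{\theta(x,2s)}\Big\}\quad(s\le1),\qquad \delta(x,s):=1\quad(s>1),
\]
and
\[
\beta(x,r):=\int_0^\infty\min\{s/r,r/s\}^{1/2}\,\delta(x,s)\frac{\di s}{s}.
\]

\begin{lemma}\label{lem:beta}
For all $x,y\in X$ and $r,u>0$, writing $u^*=\max\{u,1/u\}$, we have
\begin{gather}
2\min\{1,\sqrt r\}\le\beta(x,r)\le4,\qquad \beta(x,ur)\le\sqrt{u^*}\,\beta(x,r),\label{eq:b1}\\
|\beta(x,r)-\beta(y,r)|\le C\sqrt{\dist(x,y)/r},\label{eq:b2}\\
\min\Big\{1,\Big|\log\frac{\theta(x,ur)}{\theta(x,r)}\Big|\Big\}\le C\sqrt{u^*}\,\beta(x,r),\label{eq:b3}\\
\int_0^1\beta(x,r)\frac{\di r}{r}\le C\Big(1+\log\frac1{\theta(x,2)}\Big).\label{eq:b4}
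\end{gather}
\end{lemma}

\begin{proof}
The definition gives \eqref{eq:b1}. The inclusion $B_s(y)\subset B_{s+\dist(x,y)}(x)$ and the Bishop-Gromov inequality give $|\delta(x,s)-\delta(y,s)|\le C\min\{1,\dist(x,y)/s\}$, hence \eqref{eq:b2}.

For $r_1<r_2$, telescope along the radii $2^js_0$ and average over $s_0\in[r_1/2,r_1]$. This gives
\[
\min\Big\{1,\log\frac{\theta(x,r_1)}{\theta(x,r_2)}\Big\}\le C\int_{r_1/2}^{r_2}\delta(x,s)\frac{\di s}{s},
\]
hence \eqref{eq:b3}. Finally, telescoping and $\theta\le1$ show that $\int_0^1\delta(x,s)\di s/s\le\log(1/\theta(x,2))$, and \eqref{eq:b4} follows by Fubini's theorem.
\end{proof}

\subsection{The heat kernel}

Let $P_t$ denote the heat flow. For a fixed point $x$ we put
\[
p_s:=p(x,\cdot,s),\qquad q_s:=\frac{e^{-\dist_x^2/4s}}{\int e^{-\dist_x^2/4s}},\qquad \psi_x^t:=-2t\log p_t.
\]
For $s\le20$ the denominator of $q_s$ is comparable to $\meas(B_{\sqrt s}(x))$. The sharp Gaussian and gradient bounds of \cite[Thm.~1.2 and Cor.~1.2]{JLZ}, and the resulting bound on the time derivative \cite[Thm.~4]{Da}, can therefore be stated as follows. For $1<\lambda\le2$ and $0<s\le10$,
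\begin{equation}\label{eq:gauss}
p_s\le C_\lambda q_{\lambda s},\qquad q_s+\sqrt s\,|\nabla p_s|+s|\Delta p_s|\le C_\lambda p_{\lambda s}.
\end{equation}

Given $x$ and $t\in(0,1]$, the symbol $\cE$ stands for a nonnegative function, possibly different at each occurrence, such that
\[
\cE\le C_\epsilon\exp(\epsilon\dist_x^2/t)\qquad\text{for every }\epsilon>0.
\]
This class is closed under products and under $P_\tau$ for $\tau\le t$, and $\int\cE p_t\le C$. By \eqref{eq:gauss},
\begin{equation}\label{eq:E1}
p_t/q_t+q_t/p_t+t^{-1/2}|\nabla\psi_x^t|+|\Delta\psi_x^t|\le\cE.
\end{equation}
For a second point $y$ we always write
\[
\rho:=\dist(x,y),\qquad\zeta_t:=p(y,\cdot,t)/p_t-1.
\]
If $\rho^2\le t$, then
\begin{equation}\label{eq:E2}
|\zeta_t|+\sqrt t\,|\nabla\zeta_t|\le\rho t^{-1/2}\cE,\qquad(1+\zeta_t)^{-1}\le\cE.
\end{equation}
Indeed, the gradient bound along a geodesic from $x$ to $y$ gives $|p(y,\cdot,t)-p_t|\le C_\lambda\rho t^{-1/2}p_{\lambda t}$. Using this at time $t/2$ and applying $\nabla P_{t/2}$ gives $|\nabla(p(y,\cdot,t)-p_t)|\le C_\lambda\rho t^{-1}p_{\lambda t}$. Now divide by $p_t$ and use \eqref{eq:gauss}.

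We apply the heat flow to locally Lipschitz functions which, together with their gradients, are bounded by a multiple of $\cE$. The usual identities and gradient inequalities extend to them by multiplying with cut-off functions and using \eqref{eq:gauss}. The same applies to integration by parts against Gaussian weights.

\subsection{A quadratic form}

The Bakry-Ledoux inequality \cite[Thm.~4.3]{EKS} implies
\[
|\nabla P_\tau f|^2+\frac{2\tau}{n}(\Delta P_\tau f)^2\le e^{2\kappa\tau}P_\tau|\nabla f|^2\qquad\meas\text{-a.e.}
\]
Hence, for a function $f$ and a number $b\in\R$,
\begin{equation}\label{eq:Q}
Q_\tau(f,b):=e^{2\kappa\tau}P_\tau|\nabla f|^2-|\nabla P_\tau f|^2-4\tau b\,\Delta P_\tau f+2n\tau b^2\ge0\qquad\meas\text{-a.e.}
\end{equation}
At almost every point this is a nonnegative quadratic form on any given finite dimensional space of pairs $(f,b)$. It does not change when a constant is added to $f$. Although we will not use it, let us note that on a closed manifold
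\[
Q_\tau(f,b)=2\tau\big(|\mathrm{Hess}_f-bg|^2+(\Ric+\kappa g)(\nabla f,\nabla f)\big)+O(\tau^2).
\]

\section{The heat kernel at an almost conical scale}\label{sec:3}

If $\kappa=0$ and $X$ is a cone with tip $x$, then $Q_\tau(\psi_x^t,1)=0$. In this section we prove a quantitative version of this fact which is linear in $\beta$.

Fix $x$. By the Laplacian comparison theorem \cite{Gi}, $\sigma:=n\meas-\Delta h_x$ is a Radon measure satisfying $\sigma\ge-C\kappa\dist_x^2\meas$.

\begin{lemma}\label{lem:sigma}
For $0<s\le10$ we have $\int q_s\di|\sigma|\le C\beta(x,\sqrt s)$.
\end{lemma}

\begin{proof}
Put $r=\sqrt s$. Since $|\sigma|\le\sigma+C\dist_x^2\meas$ and $\int q_s\dist_x^2\le Cs\le C\beta(x,r)$, it is enough to bound $\int q_s\di\sigma$. Let $F(u)=(n-u^2/2)e^{-u^2/4}$. Integration by parts gives
\[
\int e^{-\dist_x^2/4s}\di\sigma=\int F(\dist_x/r)=-\int_0^\infty F'(u)\meas(B_{ur}(x))\di u.
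\]
As $\int_0^\infty F'(u)u^n\di u=0$, it remains to check that
\begin{equation}\label{eq:ratio}
\Big|\frac{\meas(B_{ur}(x))}{\meas(B_r(x))}-u^n\Big|\le C(u^{-1/2}+e^{Cu})\beta(x,r).
\end{equation}
We have $|V(ur)/V(r)-u^n|\le Cr^2e^{Cu}$. The difference between $\meas(B_{ur}(x))/\meas(B_r(x))$ and $V(ur)/V(r)$ is at most the larger of the two, which is bounded by $Ce^{Cu}$, times the left side of \eqref{eq:b3}. This proves \eqref{eq:ratio}.
\end{proof}

In the next two proofs we take $\sqrt t$ as the unit of length, so that $t=1$, and we abbreviate the original number $\beta(x,\sqrt t)$ by $\beta$. By \eqref{eq:b1} and Lemma \ref{lem:sigma}, in the new unit we have
\begin{equation}\label{eq:unit}
\kappa\le\beta,\qquad\int q_s\di|\sigma|\le Cs^{-1/4}\beta\quad(0<s\le6).
\end{equation}

\begin{lemma}\label{lem:close}
For $0<t\le1$ we have $\int q_{2t}|\nabla(\psi_x^t-h_x)|^2\le Ct\beta(x,\sqrt t)$.
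\end{lemma}

\begin{proof}
\textbf{Step 1.} We first prove that
\begin{equation}\label{eq:L1}
\int|p_1-q_1|\,e^{3\dist_x^2/16}\le C\beta.
\end{equation}
Since $|\nabla h_x|^2=2h_x$ and $\int q_s=1$, a direct computation gives
\[
(\Delta-\partial_s)q_s=\frac1{2s}\Big(q_s\sigma-\Big(\int q_s\di\sigma\Big)q_s\meas\Big).
\]
Let $\varphi$ be a compactly supported Lipschitz function with $|\varphi|\le e^{3\dist_x^2/16}$. Put $G_s=P_{1-s}\varphi$ and $\bar G_s=\int G_sq_s$. Then $\bar G_s\to P_1\varphi(x)$ as $s\to0^+$, so differentiating $\bar G_s$ yields
\begin{equation}\label{eq:duhamel}
\int\varphi(p_1-q_1)=\int_0^1\frac1{2s}\int(G_s-\bar G_s)q_s\di\sigma\,\di s.
\end{equation}
The triangle and Cauchy-Schwarz inequalities give
\[
\frac{3\dist_x(w)^2}{16}\le\frac{\dist_x(z)^2}{4s+1}+\frac{\dist(z,w)^2}{4(1-s)+1/3}.
\]
Thus \eqref{eq:gauss}, with $\lambda$ close to $1$, shows that
\[
|G_s|+\sqrt{1-s}\,|\nabla G_s|\le Ce^{\dist_x^2/(4s+1)}.
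\]
Note that $\frac1{4s}-\frac1{4s+1}\ge\frac1{20s}$. Using the gradient bound for $s\le1/2$, and the bound on $|G_s|$ for $s\ge1/2$, we obtain $|G_s-\bar G_s|q_s\le C\sqrt s\,q_{6s}$. By \eqref{eq:unit}, the right side of \eqref{eq:duhamel} is at most $C\beta\int_0^1s^{-3/4}\di s$. Taking the supremum over $\varphi$ proves \eqref{eq:L1}.

\textbf{Step 2.} The function $f=-2\log(p_1/q_1)$ differs from $\psi_x^1-h_x$ by a constant. By \eqref{eq:E1},
\[
|f|\le\cE|p_1/q_1-1|,\qquad|f|+|\nabla f|\le\cE,\qquad|\Delta f|\le\cE\meas+|\sigma|.
\]
Integrating by parts, and using $\cE q_2\le Cq_4$ and $q_4/q_1\le e^{3\dist_x^2/16}$, we get
\[
\int q_2|\nabla f|^2\le\int q_2|f|\cE+\int q_2|f|\di|\sigma|\le C\int|p_1-q_1|e^{3\dist_x^2/16}+C\int q_4\di|\sigma|\le C\beta.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:cone}
Let $0<t\le1$ and $t/2\le\tau\le t$, and put $E_x:=h_x+n\tau-P_\tau h_x$. Then
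\[
\int q_{t/4}\big(|E_x|+Q_\tau(\psi_x^t,1)\big)\le Ct\beta(x,\sqrt t).
\]
\end{proposition}

\begin{proof}
We have $E_x=\int_0^\tau P_s\sigma\di s$ and $\Delta P_\tau h_x=n-P_\tau\sigma$. By \eqref{eq:gauss},
\[
|\nabla E_x|\le C\int_0^\tau s^{-1/2}P_{2s}|\sigma|\di s,\qquad(1+\dist_x)q_{1/4}\le Cp_{1/2}.
\]
For $0<u\le2$ we have $\int p_{1/2}P_u|\sigma|=\int p_{1/2+u}\di|\sigma|\le C\int q_3\di|\sigma|\le C\beta$. Therefore
\begin{equation}\label{eq:Ex}
\int q_{1/4}\big(|E_x|+\dist_x|\nabla E_x|+|P_\tau\sigma|\big)\le C\beta.
\end{equation}
Substituting $P_\tau h_x=h_x+n\tau-E_x$ and $|\nabla h_x|^2=2h_x$ in \eqref{eq:Q} gives
\[
Q_\tau(h_x,1)=2(e^{2\kappa\tau}-1)P_\tau h_x-2E_x+2\langle\nabla h_x,\nabla E_x\rangle-|\nabla E_x|^2+4\tau P_\tau\sigma.
\]
Hence $\int q_{1/4}Q_\tau(h_x,1)\le C\beta$ by \eqref{eq:unit} and \eqref{eq:Ex}. For $f=\psi_x^1-h_x$, Lemma \ref{lem:close} gives
\[
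\int q_{1/4}Q_\tau(f,0)\le C\int p_{1/2+\tau}|\nabla f|^2\le C\int q_2|\nabla f|^2\le C\beta.
\]
We conclude because $Q_\tau(\psi_x^1,1)\le2Q_\tau(h_x,1)+2Q_\tau(f,0)$.
\end{proof}

\section{The non-collapsed case; proof of Theorem \ref{thm:main}}\label{sec:4}

\subsection{The distance lost by the heat flow}

Fix $x\ne y$ and a parameter $\eta\in(0,1/8]$, and put
\[
\cA(t):=2t\int\zeta_t^2p_t,\qquad I(t):=\int p_{\eta t}\,Q_{(1-\eta)t}(2t\zeta_t,0).
\]

\begin{proposition}\label{prop:loss}
For $\rho^2\le t\le1$ we have $\cA(t)\le C\rho^2$ and
\begin{equation}\label{eq:loss}
\eta I(t)-C\kappa t\rho^2\le-t\cA'(t)\le2I(t)+2\eta\big(\cA(\eta t)-\cA(t)\big)+C\kappa t\rho^2.
\end{equation}
The constant $C$ does not depend on $\eta$.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{eq:E2}. Fix $t$ and let $w=2t\zeta_t$, so that $P_tw(x)=0$. For $0<u\le t$ put
\[
W(u):=e^{2\kappa u}\int p_u|\nabla P_{t-u}w|^2,\qquad\bar W(u):=\frac1u\int_0^uW(s)\di s,\qquad U(u):=\frac1{2u}\int p_u(P_{t-u}w)^2.
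\]
By \eqref{eq:Q} with $b=0$, the function $W$ is nondecreasing, and
\[
W(t)-W(\eta t)=e^{2\kappa\eta t}I(t).
\]
Moreover $W\le C\rho^2$ by \eqref{eq:E2}. Since $\frac{\di}{\di u}\int p_u(P_{t-u}w)^2=2\int p_u|\nabla P_{t-u}w|^2$, we have
\begin{equation}\label{eq:WU}
|\bar W(u)-U(u)|\le C\kappa t\rho^2,\qquad U(t)=\cA(t).
\end{equation}
The heat equation for $p(x,\cdot,t)$ and $p(y,\cdot,t)$ gives $\frac{\di}{\di t}\int\zeta_t^2p_t=-2\int|\nabla\zeta_t|^2p_t$. Hence
\begin{equation}\label{eq:derA}
-t\cA'(t)=\int|\nabla w|^2p_t-\cA(t)=W(t)-\bar W(t)+O(\kappa t\rho^2).
\end{equation}
By monotonicity, $W(t)-\bar W(t)\ge\eta(W(t)-W(\eta t))$. This proves the first inequality in \eqref{eq:loss}.

Monotonicity also gives $\bar W(t)\ge\eta\bar W(\eta t)+(1-\eta)W(\eta t)$. Using this twice, we obtain
\begin{equation}\label{eq:twice}
\begin{split}
W(t)-\bar W(t)&\le W(t)-W(\eta t)+\eta\big(W(\eta t)-\bar W(\eta t)\big)\\
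&\le2I(t)+2\eta\big(\bar W(t)-\bar W(\eta t)\big).
\end{split}
\end{equation}
On the other hand, the semigroup property and the Cauchy-Schwarz inequality show that
\[
\cA(t)=P_tw(y)-P_tw(x)=\int(P_{t-u}w)\,\zeta_up_u\le\sqrt{U(u)\cA(u)}\le\frac{U(u)+\cA(u)}2.
\]
Thus $U(t)-U(\eta t)\le\cA(\eta t)-\cA(t)$. Together with \eqref{eq:WU}, \eqref{eq:derA} and \eqref{eq:twice}, this proves the second inequality.
\end{proof}

The next lemma gives an initial lower bound for $\cA$. It is important that $c_0$ does not depend on $L$.

\begin{lemma}\label{lem:initial}
There is $c_0=c_0(n)>0$ with the following property. For every $L\ge1$ there is $\epsilon=\epsilon(n,L)>0$ such that if $\beta(x,\rho)\le\epsilon$ and $\beta(y,\rho)\le\epsilon$, then $L\rho^2\le1$ and $\cA(L\rho^2)\ge c_0\rho^2$.
\end{lemma}

\begin{proof}
Put $t=L\rho^2$. For small $\epsilon$, \eqref{eq:b1} gives $t\le1$, and it bounds $\beta(x,\sqrt t)$ and $\beta(y,\sqrt t)$ by $L^{1/4}\epsilon$. Consider $E_x$ from Proposition \ref{prop:cone} with $\tau=t$. On $B_{2\sqrt t}(x)$ it is $C\sqrt t$-Lipschitz, and the mean of $|E_x|$ there is at most $CtL^{1/4}\epsilon$. By the Bishop-Gromov inequality,
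\[
|E_x|\le Ct(L^{1/4}\epsilon)^{1/(n+1)}\qquad\text{on }\bar B_{\sqrt t}(x).
\]
The same holds for $E_y$. We may therefore choose $\epsilon$ so that $|E_x|$ and $|E_y|$ are at most $\rho^2/8$ at both $x$ and $y$.

For $f=h_x-h_y$ we have $P_tf=f-E_x+E_y$ and $f(y)-f(x)=\rho^2$. Also $|f|\le\rho(\dist_x+\rho)$. Consequently
\[
\frac{\rho^2}{2}\le P_tf(y)-P_tf(x)=\int f\zeta_tp_t\le\Big(\int f^2p_t\Big)^{1/2}\Big(\frac{\cA(t)}{2t}\Big)^{1/2}\le C\rho\sqrt{\cA(t)}.\qedhere
\]
\end{proof}

\subsection{The correction term}

We now construct a map whose squared increments recover $\int I(t)\di t/t$. In this subsection the constants in $\cE$ may depend on $\eta$. For $0<t\le1$ put
\[
T_x:=(\psi_x^t,1),\qquad\pi_x:=p(x,\cdot,\eta t),\qquad Q:=Q_{(1-\eta)t}.
\]
Let $Q[\cdot,\cdot]$ be the bilinear form associated with $Q$, and define
\begin{equation}\label{eq:kernel}
k_t(x,y):=\int\frac{2\pi_x\pi_y}{\pi_x+\pi_y}\,Q[T_x,T_y].
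\end{equation}
The kernel $2ab/(a+b)=2\int_0^\infty ae^{-as}be^{-bs}\di s$ is positive semidefinite on $(0,\infty)$. By \eqref{eq:Q} and the Schur product theorem, $k_t$ is a positive semidefinite kernel on $X$. It is a Borel function of $t$, and Proposition \ref{prop:cone} gives $k_t(x,x)\le C_\eta t$. Hence $\int_0^1k_t\di t/t$ is a finite positive semidefinite kernel, and so it is the Gram kernel of a map $\Psi$ from $X$ to a Hilbert space. Thus
\[
\|\Psi(x)-\Psi(y)\|^2=\int_0^1N_t\frac{\di t}{t},\qquad N_t:=k_t(x,x)+k_t(y,y)-2k_t(x,y),
\]
and $0\le N_t\le C_\eta t$.

\begin{lemma}\label{lem:N}
For $\rho^2\le t\le1$ we have
\[
\frac12I(t)-C_\eta\frac{\rho^3}{\sqrt t}\le N_t\le3I(t)+C_\eta\frac{\rho^3}{\sqrt t}+C_\eta\rho^2\beta(x,\sqrt t).
\]
\end{lemma}

\begin{proof}
Expanding the squares shows that
\begin{equation}\label{eq:N}
N_t=\int\frac{\pi_x\pi_y\,Q(T_x-T_y)+Q(\pi_xT_x-\pi_yT_y)}{\pi_x+\pi_y}.
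\end{equation}
In the last term, $\pi_x$ and $\pi_y$ are treated as scalars at the point of integration.

We have $T_x-T_y=(2t\log(1+\zeta_t),0)$. By \eqref{eq:E2},
\[
|\nabla(2t\zeta_t)|\le\rho\cE,\qquad\big|\nabla\big(2t\log(1+\zeta_t)-2t\zeta_t\big)\big|\le\rho^2t^{-1/2}\cE.
\]
Since $0\le Q(f,0)\le CP_{(1-\eta)t}|\nabla f|^2$, it follows that
\[
Q(T_x-T_y)\le\rho^2\cE,\qquad|Q(T_x-T_y)-Q(2t\zeta_t,0)|\le\rho^3t^{-1/2}\cE.
\]
As in \eqref{eq:E2}, we also have $|\pi_x-\pi_y|\le\rho t^{-1/2}\cE\pi_x$. Therefore
\begin{equation}\label{eq:mainterm}
\Big|\int\pi\,Q(T_x-T_y)-I(t)\Big|\le C_\eta\frac{\rho^3}{\sqrt t}\qquad\text{for }\pi=\pi_y\text{ and for }\pi=\min\{\pi_x,\pi_y\}.
\end{equation}
The lower bound follows by discarding the second term in \eqref{eq:N}, because $\pi_x\pi_y/(\pi_x+\pi_y)\ge\frac12\min\{\pi_x,\pi_y\}$.

For the upper bound, write $\pi_xT_x-\pi_yT_y=\pi_y(T_x-T_y)+(\pi_x-\pi_y)T_x$. Then
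\[
N_t\le3\int\pi_yQ(T_x-T_y)+2\int\frac{(\pi_x-\pi_y)^2}{\pi_x}Q(T_x).
\]
Since $\eta\le1/8$, the weight in the last integral is at most $C_\eta\rho^2t^{-1}q_{t/4}$. Now apply \eqref{eq:mainterm} and Proposition \ref{prop:cone}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\kappa_0=\kappa_0(n)\in(0,1]$ be the constant chosen in Step 2 below. After rescaling we may assume that $X$ is an $\RCD(-\kappa,n)$ space with $\kappa\le\kappa_0$, and that $1\le R\le C(n,K^-R^2)$. Put $B=B_R(o)$ and $\Lambda=1+\log(1/v)$. For $x\in B$ we have $\theta(x,2)\ge\theta(x,2R)\ge c_Rv$, so \eqref{eq:b4} gives
\begin{equation}\label{eq:budget}
\int_0^1\beta(x,r)\frac{\di r}{r}\le C_R\Lambda.
\end{equation}
Consider the map
\[
G(x):=\big(\sqrt{p(x,\cdot,1)},\,\Psi(x)\big),
\]
whose first component takes values in $L^2(X,\meas)$. For $\rho\le1$, \eqref{eq:E2} shows that
\begin{equation}\label{eq:top}
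\big\|\sqrt{p(x,\cdot,1)}-\sqrt{p(y,\cdot,1)}\big\|_{L^2}^2=\int(\sqrt{1+\zeta_1}-1)^2p_1=\frac18\cA(1)+O(\rho^3).
\end{equation}

\textbf{Step 1.} \emph{For $x,y\in B$ we have $\|G(x)-G(y)\|^2\le C_{\eta,R}\Lambda\rho^2$.}

The map $G$ is bounded by $C_\eta$, so we may assume $\rho\le1$. The first component is controlled by \eqref{eq:top}. Since $N_t\le C_\eta t$, the times $t\le\rho^2$ contribute at most $C_\eta\rho^2$ to $\|\Psi(x)-\Psi(y)\|^2$. Proposition \ref{prop:loss} gives
\[
\eta\int_{\rho^2}^1I(t)\frac{\di t}{t}\le\cA(\rho^2)+C\rho^2\le C\rho^2.
\]
The claim now follows from Lemma \ref{lem:N} and \eqref{eq:budget}.

\textbf{Step 2.} \emph{We can choose $\eta,\kappa_0,\epsilon>0$, depending only on $n$, so that $\|G(x)-G(y)\|\ge c\rho$ whenever $\beta(x,\rho)\le\epsilon$ and $\beta(y,\rho)\le\epsilon$.}

Let $L\ge1/\eta$, let $\epsilon=\epsilon(n,L)$ be given by Lemma \ref{lem:initial}, and put $t_0=L\rho^2\le1$. Since $\eta t_0\ge\rho^2$ and $\cA\ge0$,
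\[
\int_{t_0}^1\big(\cA(\eta t)-\cA(t)\big)\frac{\di t}{t}\le\int_{\eta t_0}^{t_0}\cA(t)\frac{\di t}{t}\le C\rho^2\log\frac1\eta.
\]
Integrate the second inequality of \eqref{eq:loss} over $[t_0,1]$ with respect to $\di t/t$. Using Lemmas \ref{lem:initial} and \ref{lem:N} and \eqref{eq:top}, we obtain
\begin{align*}
c_0\rho^2\le\cA(t_0)&\le\cA(1)+2\int_{t_0}^1I(t)\frac{\di t}{t}+C\Big(\eta\log\frac1\eta+\kappa_0\Big)\rho^2\\
&\le8\|G(x)-G(y)\|^2+\Big(C\eta\log\frac1\eta+C\kappa_0+\frac{C_\eta}{\sqrt L}\Big)\rho^2.
\end{align*}
Choose first $\eta$ and $\kappa_0$ small, and then $L$ large, so that the last bracket is at most $c_0/2$. This proves the claim and fixes all the parameters.

\textbf{Step 3.} \emph{The remaining pairs.}

By \eqref{eq:b2} there is $\gamma=\gamma(n)\in(0,1]$ such that $\beta(x,r)>\epsilon$ implies $\beta(\cdot,r)\ge\epsilon/2$ on $B_{\gamma r}(x)$. Put $\epsilon'=\frac\epsilon2\sqrt{\gamma/6}$.

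For $k\ge0$ let $r_k=2^{-k}R$, and choose a maximal $r_k$-separated subset of $B$. Call a point $z$ of this subset \emph{active} if $\beta(\cdot,r_k)\ge\epsilon'$ on $B_{2r_k}(z)$. Let $H$ be the map whose coordinates are the $1$-Lipschitz functions $(2r_k-\dist_z)_+$, for all $k$ and all active $z$.

By \eqref{eq:b1} and \eqref{eq:budget}, each $x\in B$ satisfies $\beta(x,r_k)\ge\epsilon'$ for at most $C_R\Lambda$ indices $k$. For each $k$, the balls $B_{2r_k}(z)$ have overlap at most $C_R$. So at most $C_R\Lambda$ coordinates of $H$ are nonzero at any point of $B$, and
\[
\|H(x)-H(y)\|_{\ell^2}^2\le C_R\Lambda\rho^2.
\]

Suppose that $x,y\in B$ and $\beta(x,\rho)>\epsilon$. Choose $k$ with $\gamma\rho/6<r_k\le\gamma\rho/3$, and a point $z$ of the $k$-th subset with $\dist(x,z)\le r_k$. Then $B_{2r_k}(z)\subset B_{\gamma\rho}(x)$, so $z$ is active by \eqref{eq:b1}. Its coordinate is at least $r_k$ at $x$ and vanishes at $y$. Thus $\|H(x)-H(y)\|\ge\gamma\rho/6$. The case $\beta(y,\rho)>\epsilon$ is symmetric.

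The map $F=(G,H)$ therefore satisfies $c\rho\le\|F(x)-F(y)\|\le C_R\sqrt\Lambda\,\rho$ on $B$. Its image is separable, so we may regard it as a map into $\ell^2$. \hfill$\square$

\begin{proof}[Proof of Corollary \ref{cor:avr}]
By the Bishop-Gromov inequality, Theorem \ref{thm:main} applies to every ball $B_j(o)$ with the same constants. Normalize the embeddings $F_j$ so that $F_j(o)=0$ and $\dist(x,y)\le\|F_j(x)-F_j(y)\|\le C\sqrt{1+\log(1/v)}\,\dist(x,y)$. The kernels $\langle F_j(x),F_j(y)\rangle$ subconverge locally uniformly to a positive semidefinite kernel, which is the Gram kernel of the required embedding.
\end{proof}

\section{The collapsed case; proof of Theorem \ref{thm:counter}}\label{sec:5}

\subsection{An obstruction from the Heisenberg group}

Let $\mathbb H=\R^2\times\R^2\times\R$, with the product
\[
(x,y,z)(x',y',z')=(x+x',y+y',z+z'+x\cdot y').
\]
The components of $\di x$ and $\di y$, and the form $\omega=\di z-x\cdot\di y$, are left invariant. Write $Z^z=(0,0,z)$. The lattice $\Gamma$ of integer points is generated by the set $S$ consisting of the elements $(\pm e_i,0,0)$ and $(0,\pm e_i,0)$. Let $\Gamma_N$ be the ball of radius $N$ in the word metric. Recall that $|\Gamma_N|$ is comparable to $N^6$ and that $Z^k$ has word length $O(\sqrt k)$.

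The isoperimetric inequality of Naor-Young \cite[Thm.~1.1]{NY}, in its functional form, states that every finitely supported $\phi:\Gamma\to L^1$ satisfies
\begin{equation}\label{eq:NY}
\bigg(\sum_{k\ge1}\frac1{k^2}\Big(\sum_{\xi\in\Gamma}\|\phi(\xi Z^k)-\phi(\xi)\|_{L^1}\Big)^2\bigg)^{1/2}\le C\sum_{\xi\in\Gamma}\sum_{\alpha\in S}\|\phi(\xi\alpha)-\phi(\xi)\|_{L^1}.
\end{equation}
In this section $C$ and $c$ are absolute constants.

\begin{lemma}\label{lem:obstruction}
There is $C_1\in\mathbb N$ such that the following holds for every $N\in\mathbb N$. Let $\iota$ be a map from $\Gamma_{C_1N}$ to a metric space, and let $A>0$ and $\rho_k\ge0$. Assume that, whenever both points lie in $\Gamma_{C_1N}$,
\[
\dist(\iota(\xi),\iota(\xi\alpha))\le A\quad(\alpha\in S),\qquad\dist(\iota(\xi),\iota(\xi Z^k))\ge\rho_k\quad(1\le k\le N^2).
\]
If the image of $\iota$ embeds into $L^1$ with distortion $D$, then
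\[
D^2\ge cA^{-2}\sum_{k\le N^2}\frac{\rho_k^2}{k^2}.
\]
\end{lemma}

\begin{proof}
Choose $C_0\in\mathbb N$ so that $\xi Z^k\in\Gamma_{C_0N}$ for all $\xi\in\Gamma_N$ and $k\le N^2$, and put $C_1=3C_0$. Let $F$ be the embedding, normalized as in the introduction and so that $F(\iota(0))=0$. Take $\chi:\Gamma\to[0,1]$ equal to $1$ on $\Gamma_{C_0N}$, vanishing outside $\Gamma_{2C_0N}$, and $(C_0N)^{-1}$-Lipschitz. For $\phi=\chi\cdot(F\circ\iota)$, each term on the right of \eqref{eq:NY} is at most $4AD$, and at most $CN^6$ terms are nonzero. On the left, the $k$-th inner sum is at least $|\Gamma_N|\rho_k$ for $k\le N^2$.
\end{proof}

\subsection{Metrics of positive Ricci curvature}

For $u\in\R$ put
\[
\vartheta(u):=\frac{1}{\langle u\rangle^{1/2}\log\langle u\rangle},\qquad\langle u\rangle:=(100+u^2)^{1/2}.
\]
Then
\begin{equation}\label{eq:theta}
\vartheta^2\le\frac1{50},\qquad|(\log\vartheta)'|\le\frac12,\qquad|(\log\vartheta)''|\le\frac12,\qquad\int_\R\vartheta^2\di u<\infty,
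\end{equation}
whereas $\vartheta$ is not integrable on either half-line.

Fix $\varepsilon\in(0,1]$. For $r\ge0$ let $s=\sqrt{\varepsilon^2+r^2}$ and $u=\log s$, and define
\[
f(r):=r\sqrt{\varepsilon/s},\qquad a(r):=\exp\Big(\int_u^\infty\vartheta(\tau)^2\di\tau\Big),\qquad b(r):=\frac{\vartheta(u)}{s}.
\]
Note that $1\le a\le C$, uniformly in $\varepsilon$. Using polar coordinates on $\R^{20}$, consider the following metric on $\R^{20}\times\mathbb H\cong\R^{25}$:
\begin{equation}\label{eq:metric}
g_\varepsilon:=\di r^2+f^2g_{\mathbb S^{19}}+a^2(|\di x|^2+|\di y|^2)+b^2\omega^2.
\end{equation}
The function $f$ is odd with $f'(0)=1$, and $a,b$ are even. So $g_\varepsilon$ is smooth. It is complete and invariant under left translations of $\mathbb H$.

\begin{lemma}\label{lem:ricci}
The metric $g_\varepsilon$ has positive Ricci curvature.
\end{lemma}

\begin{proof}
Primes denote derivatives in $r$. Put $\mu_f=f'/f$, $\mu_a=a'/a$, $\mu_b=b'/b$ and $m=19\mu_f+4\mu_a+\mu_b$. We have $u'=r/s^2$ and $|u''|\le s^{-2}$. A direct computation with \eqref{eq:theta} gives
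\begin{gather*}
\mu_f\ge\frac1{2r},\qquad-\frac{f''}{f}=\frac{6\varepsilon^2+r^2}{4s^4}\ge\frac1{4s^2},\qquad0<f'\le1,\\
\mu_a=-\vartheta^2u',\qquad|\mu_a'|\le\frac{2\vartheta^2}{s^2},\qquad\frac{u'}2\le-\mu_b\le\frac{3u'}2,\qquad|\mu_b'|\le\frac2{s^2}.
\end{gather*}
In particular $m\ge7/r$, so $mu'\ge7s^{-2}$.

The Ricci tensor is diagonal in the orthonormal frame suggested by \eqref{eq:metric}. This follows from the symmetries of the sphere and from the automorphisms of $\mathbb H$ that change the signs of $(x_1,y_1)$, of $(x_2,y_2)$, or of $(y,z)$. On a slice $\mathbb H$, the Ricci curvature is $-b^2/2a^4$ in the horizontal directions and $b^2/a^4$ in the central direction. The standard formulas for a metric $\di r^2+g_r$ then give, in the radial, spherical, horizontal and central directions respectively,
\begin{align*}
-19\frac{f''}f-4(\mu_a'+\mu_a^2)-(\mu_b'+\mu_b^2)&\ge\Big(\frac{19}4-\frac14-\frac{17}4\Big)s^{-2},\\
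18\frac{1-f'^2}{f^2}-\frac{f''}f-\mu_f(4\mu_a+\mu_b)&\ge\frac14s^{-2},\\
-\frac{b^2}{2a^4}-\mu_a'-m\mu_a&\ge\Big(-\frac12-2+7\Big)\vartheta^2s^{-2},\\
\frac{b^2}{a^4}-\mu_b'-m\mu_b&\ge\Big(-2+\frac72\Big)s^{-2}.
\end{align*}
All four lower bounds are positive, and they extend to $r=0$ by continuity.
\end{proof}

We identify $\mathbb H$ with $\{0\}\times\mathbb H$.

\begin{lemma}\label{lem:length}
Let $|z'|\ge z>0$. If a curve of $g_\varepsilon$-length $\ell$ joins $\xi\in\mathbb H$ to $\xi Z^{z'}$, then
\[
\varepsilon^2+\ell^2\ge cz\,\vartheta(\log z).
\]
\end{lemma}

\begin{proof}
By left invariance we may assume $\xi=0$. Put $s=\sqrt{\varepsilon^2+\ell^2}$. The curve stays in $\{r\le\ell\}$. Since $a\ge1$ and $b$ is decreasing, along the curve we have $|\int x\cdot\di y|\le\ell^2$ and $\int|\omega|\le\ell/b(\ell)$. Hence
\begin{equation}\label{eq:z}
z\le\frac{2s^2}{\vartheta(\log s)}.
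\end{equation}
If $s^2\ge z$ there is nothing to prove. Otherwise, \eqref{eq:z} and the bound $\log(1/\vartheta(u))\le|u|+C$ give
\[
2\log s<\log z\le2\log s+|\log s|+C.
\]
Thus $|\log s|\le|\log z|+C$, so $\vartheta(\log s)\ge c\,\vartheta(\log z)$. The conclusion follows from \eqref{eq:z}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:counter}}

Let us prove (1), using the metric $g_1$ and the origin $o$. Apply Lemma \ref{lem:obstruction} to the inclusion of $\Gamma_{C_1N}$ into $\mathbb H$. We can take $A=a(0)\le C$, and the image lies in $B_{CN}(o)$. By Lemma \ref{lem:length} we can take $\rho_k^2=(ck\vartheta(\log k)-1)_+$. Therefore every embedding of $B_{CN}(o)$ into $L^1$ has distortion $D$ with
\[
D^2\ge c\sum_{k\le N^2}\frac{\vartheta(\log k)}k-C\ge c\,\frac{\sqrt{\log N}}{\log\log N}
\]
for large $N$. Together with Lemma \ref{lem:ricci}, this proves (1).

Next let us prove (2). Take the quotient of $\{r\le2\}$ by the left action of $\Gamma$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ for $r\le1$ and to $0$ near $r=2$. Replace each $\varphi\in\{\log f,\log a,\log b\}$ by $\varphi(1)+\chi\cdot(\varphi-\varphi(1))$. The resulting metric is a product near $r=2$, so its double is a closed manifold $M_\varepsilon$.

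On $[1,2]$, the new functions $f,a,b$ are bounded above, $a\ge1$, and the first two derivatives of their logarithms are bounded, all uniformly in $\varepsilon$. The formulas in the proof of Lemma \ref{lem:ricci} show that $\Ric_{M_\varepsilon}\ge K$ for an absolute constant $K<0$. The diameters are uniformly bounded too, since every point lies within distance $2$ of the slice $\{r=2\}$. By compactness and stability of the $\RCD$ condition \cite{EKS}, along some sequence $\varepsilon\to0$ the manifolds $M_\varepsilon$, with normalized volume, converge to a compact $\RCD(K,25)$ space $X$.

We claim that the images in $M_\varepsilon$ of $\xi$ and $\xi Z^z$, for $\xi\in\mathbb H$ and $0<z\le1/2$, satisfy
\begin{equation}\label{eq:quotient}
\varepsilon^2+\dist(\xi,\xi Z^z)^2\ge cz\,\vartheta(\log z).
\end{equation}
It suffices to consider curves of length at most $1/2$. Such a curve stays in $\{r\le1/2\}$ and lifts to a curve from $\xi$ to $\xi'\xi Z^z$ for some $\xi'\in\Gamma$. Its horizontal displacement is an integer vector of norm less than $1$, so $\xi'=Z^j$ for some $j\in\mathbb Z$. Since $|z+j|\ge z$, Lemma \ref{lem:length} proves \eqref{eq:quotient}.

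Fix $N$ and put $t=1/(2N)$. Map $\Gamma_{C_1N}$ into $M_\varepsilon$ by the automorphism $(x,y,z)\mapsto(tx,ty,t^2z)$ followed by the projection. Passing to a subsequential limit gives a map $\iota:\Gamma_{C_1N}\to X$. By \eqref{eq:quotient}, it satisfies the assumptions of Lemma \ref{lem:obstruction} with $A=Ct$ and $\rho_k^2=ckt^2\vartheta(\log(kt^2))$. If $X$ embedded into $L^1$ with distortion $D$, we would have
\[
D^2\ge c\sum_{k\le N^2}\frac1k\,\vartheta\Big(\log\frac k{4N^2}\Big)\ge c\int_{-2\log(2N)}^{-\log4}\vartheta(u)\di u
\]
for every $N$. The right side tends to infinity as $N\to\infty$, which is a contradiction. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{AHPT} L. Ambrosio, S. Honda, J. W. Portegies, D. Tewodrose, \emph{Embedding of $\RCD^*(K,N)$ spaces in $L^2$ via eigenfunctions}, J. Funct. Anal. 280 (2021).
\bibitem{A} P. Assouad, \emph{Plongements lipschitziens dans $\R^n$}, Bull. Soc. Math. France 111 (1983).
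\bibitem{BBG} P. B\'erard, G. Besson, S. Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. 4 (1994).
\bibitem{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. 55 (1997).
\bibitem{DG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{DZ} G. De Philippis, J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of $\RCD$ spaces}, Manuscripta Math. 171 (2023).
\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).
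\bibitem{EB} S. Eriksson-Bique, \emph{Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds}, Geom. Topol. 22 (2018).
\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem{Gi} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{GM} N. Gigli, C. Mantegazza, \emph{A flow tangent to the Ricci flow via heat kernels and mass transport}, Adv. Math. 250 (2014).
\bibitem{HS} S. Honda, Y. Sire, \emph{Sobolev mappings between $\RCD$ spaces and applications to harmonic maps: a heat kernel approach}, J. Geom. Anal. 33 (2023).
\bibitem{HZ} S. Honda, X. Zhu, \emph{A characterization of non-collapsed $\RCD(K,N)$ spaces via Einstein tensors}, arXiv preprint (2020).
\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
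\bibitem{KLMN} R. Krauthgamer, J. R. Lee, M. Mendel, A. Naor, \emph{Measured descent: a new embedding method for finite metrics}, Geom. Funct. Anal. 15 (2005).
\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{NY} A. Naor, R. Young, \emph{Vertical perimeter versus horizontal perimeter}, Ann. of Math. 188 (2018).
\bibitem{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004).
\bibitem{O} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of noncollapsed $\RCD$ spaces}, preprint (2026), github.com/openai/math.
\bibitem{PW} J. Pan, G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).
\bibitem{W} G. Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988).
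\bibitem{Z} V. Zolotov, \emph{Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces}, arXiv preprint (2019).
\end{thebibliography}

\end{document}
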